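\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=2.5cm,bottom=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\te}{\tilde{\eta}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sf}{sf}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Exact localization of eta forms]{An exact localization formula for Bismut-Cheeger eta forms}
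\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a localization formula for equivariant Bismut-Cheeger eta forms under a fiberwise circle action. It holds at every group element, the identity included, and it has no undetermined term. The eta form equals an eta form of the fixed point set, plus residues of explicit integrals, minus the Chern character of the higher spectral flow of the Witten deformation.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

By the theorem of Atiyah and Segal \cite{AS68}, the index of an equivariant Dirac operator can be computed on the fixed point set. The eta invariant \cite{APS75} and its version for families, the Bismut-Cheeger eta form \cite{BC89}, are global spectral quantities, and it is much less clear how far they localize. Liu \cite{Liu19,Liu21,Liu} proved variation, embedding and adiabatic limit formulas for equivariant eta forms. In these formulas the integral ambiguity is accounted for by the higher spectral flow of Dai and Zhang \cite{DZ98}.

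We add a localization formula of the same precision. It is valid at all group elements. At the identity it is a formula for the ordinary eta form, and over a point it gives the Atiyah-Patodi-Singer eta invariant as a real number. Nothing is assumed about the kernels or the isotropy groups.

\subsection{Localization at generic elements}

The first localization theorem for eta invariants is due to Liu and Ma. Let $X$ be a closed odd dimensional spin$^c$ manifold with a circle action and invariant geometry. Let $E$ be an equivariant bundle and $N$ the normal bundle of $X^{S^1}$.

\begin{thm}\label{thm:LM}\cite{LM20}
On the set of $z\in S^1$ with $X^z=X^{S^1}$, the reduced equivariant eta invariant of $(X,E)$ differs from that of $X^{S^1}$, twisted by $E$ and a suitable truncation of $\lambda_{-1}(N^*)^{-1}$, by a rational function of $z$ with integer coefficients.
\end{thm}

They recently extended this to eta forms and torus actions \cite{LM26}. Outside an exceptional subset of the torus, the remainder is then the quotient of a polynomial with coefficients in $K^*(B)$, where $B$ is the base, by an integer polynomial.

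Two questions are left open by these statements. They assert that the remainder exists, without computing it. They also exclude the identity element, and so give no formula for the eta invariant itself. Such formulas are known for some actions without fixed points, notably circle bundles \cite{Dai91,Zh94}, homogeneous spaces \cite{Go09} and Seifert fibrations \cite{Go14}. We answer both questions for arbitrary circle actions.

\subsection{The terms of the formula}\label{s12}

Let $G$ be a compact Lie group with a homomorphism from $S^1=\{|z|=1\}$ to its center. We write $gz$ for the product of $g\in G$ and the image of $z$. For a connected group one passes to a maximal torus, which meets every conjugacy class, and chooses any circle in it.

A \emph{family} $(W,E)$ consists of
\begin{itemize}
\item a submersion $W\to B$ of closed $G$-manifolds, where $G$ acts trivially on $B$ and all components of the fiber $X$ have dimensions of the same parity;
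\item an equivariant spin$^c$ structure on $TX$, with spinor bundle $\mS$ and determinant line $L$, and a $\Z_2$-graded equivariant Hermitian bundle $E$;
\item an invariant geometry, that is, a horizontal subbundle, a metric on $TX$, and Hermitian connections on $L$ and $E$.
\end{itemize}
Let $D$ be the fiberwise Dirac operator on $\mS\widehat\otimes E$. If $\dim X$ is odd, this means $D^{E_+}\oplus(-D^{E_-})$. The local index form on $W^g$ is
$$\omega_g=\Td_g\,\ch_g(E),\qquad \Td_g=\widehat{\mathrm A}_g(TX)\ch_g(L^{1/2}).$$

A \emph{perturbation} is an equivariant family $A$ of bounded self-adjoint pseudodifferential operators, odd if $\dim X$ is even, such that $D+A$ is invertible. It defines the eta form
$$\te_g(W,E;A)\in\Omega^*(B)/d\Omega^*(B),\qquad g\in G;$$
see \cite[Definition 2.2]{Liu}. If $\dim X$ is odd and $\ker D$ is a vector bundle, the projection onto $\ker D$ is a perturbation. By \cite[Proposition 2.3]{Liu}, it gives the reduced Bismut-Cheeger form $\te^{BC}_g+\frac12\ch_g(\ker D)$. Over a point this is the reduced eta invariant $\bar\eta_g(D)$.

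\medskip
\textbf{The fixed point family.} Let $F=W^{S^1}$. Give its normal bundle $N$ the complex structure in which all weights of $S^1$ are positive, and let $r$ be its complex rank. The identity $\mS|_F=\mS_F\widehat\otimes\Lambda N$ defines a spin$^c$ structure on the fibers of $F\to B$. The two expansions of $E/\lambda_{-1}(N^*)$ are
$$E^\infty=E|_F\otimes\Sym N^*,\qquad E^0=(-1)^rE|_F\otimes\det N\otimes\Sym N,$$
where the sign acts on the grading. For $\star\in\{0,\infty\}$, let $E^\star_k$ be the part of $E^\star$ such that $\mS_F\otimes E_k^\star$ has weight $k$. Then
\begin{equation}\label{eq:R}
R=\bigoplus_{k\ge0}E_k^\infty\ \oplus\ \bigoplus_{k<0}E^0_k
\end{equation}
is a graded equivariant bundle of finite rank over $F$, with a connection.

\medskip
\textbf{The local term.} Let $K$ be the vector field which generates $s\mapsto e^{2\pi\ii s}$. For an invariant connection $\nabla$, put $\Omega=\frac{\ii}{2\pi}\nabla^2$. Define its moment $m$ by requiring that the infinitesimal action on sections be $-\nabla_K+2\pi\ii\,m$. Replacing each $\Omega$ by $\Omega+wm$ in $\omega_g$ gives a power series $\omega_g(w)$, which is closed for $d_w=d-w\,i_K$ \cite[\S7.1]{BGV}.

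Let $\widehat W$ be the real blow-up of $W$ along $F$. Its boundary is the sphere bundle of $N$. Choose a $G$-invariant $1$-form $\vartheta$ on $\widehat W$ with $\vartheta(K)=1$, whose pull-back to the boundary is
\begin{equation}\label{eq:theta}
\langle K,\nabla^Nv\rangle/|K|^2.
\end{equation}
Here $v$ is the tautological section of $N$. If $B$ is a point, one can take $\vartheta=\langle K,\cdot\rangle/|K|^2$. Set
\begin{equation}\label{eq:b}
\beta=\frac{\vartheta}{d\vartheta-w}=-\sum_{j\ge0}\frac{\vartheta\,(d\vartheta)^j}{w^{j+1}},\qquad
b_g(w)=\int_{(W^g\setminus F)/B}\beta\,\omega_g(w),
\end{equation}
\begin{equation}\label{eq:L}
\mL_g(W,E)=\sum_{\zeta\in S^1}\Res_{w=0}\frac{b_{g\zeta}(w)}{1-\zeta^{-1}e^{-w}}.
\end{equation}
The integrand in \eqref{eq:b} is smooth on the blow-up. Call $\zeta$ \emph{exceptional} for $g$ if $W^{g\zeta}\ne F^g$. Only such $\zeta$ contribute to \eqref{eq:L}. They are finite in number, because the compact abelian group generated by $g$ and $S^1$ has finitely many stabilizers on $W$.

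\medskip
\textbf{The spectral flow.} Let $\mH_k$ be the bundle over $B$ of fiberwise $L^2$ sections of weight $k$. The Witten deformation
\begin{equation}\label{eq:DT}
D_T=D-\ii\,T\,c(K)
\end{equation}
preserves $\mH_k$. There it converges to the Dirac operator of $(F,E_k^\infty)$ as $T\to+\infty$, and to that of $(F,E_k^0)$ as $T\to-\infty$. The comparison is made by a map $J_T$ which multiplies a section over $F$ by a Gaussian and a cut-off function; see Section \ref{s4}. If $A_k$ is a perturbation of $(F,E_k^\star)$, we get a higher spectral flow
\begin{equation}\label{eq:sfk}
\Sf_k^\star=\Sf_G\big\{(D+A)|_{\mH_k},\ (D_T+J_TA_kJ_T^*)|_{\mH_k}\big\}\in K_G^*(B),
\end{equation}
where $T\gg0$ if $\star=\infty$ and $T\ll0$ if $\star=0$. A perturbation $A_F$ of $(F,R)$ splits into such $A_k$ according to \eqref{eq:R}. We put
\begin{equation}\label{eq:sf}
\Sf(A,A_F)=\sum_{k\ge0}\Sf_k^\infty+\sum_{k<0}\Sf_k^0 .
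\end{equation}
This sum turns out to be finite.

\subsection{Localization formula}

\begin{thm}\label{thm:main}
Let $A$ and $A_F$ be perturbations of $(W,E)$ and $(F,R)$. For every $g\in G$, modulo exact forms on $B$,
\begin{equation}\label{eq:main}
\te_g(W,E;A)=\te_g(F,R;A_F)+\mL_g(W,E)-\ch_g\big(\Sf(A,A_F)\big).
\end{equation}
\end{thm}

Perturbations require the family index to vanish, but this is no restriction. The families $(W,E)$ and $(F,R)$ always have the same index, so in general one applies the theorem to the disjoint union of $(W,E)$ and $(F,R^{\op})$, where $R^{\op}$ is $R$ with the opposite grading.

If $B$ is a point and $\dim X$ is odd, the case $g=e$ reads
\begin{equation}\label{eq:point}
\bar\eta(D)=\bar\eta(D_F^R)+\sum_{\zeta}\Res_{w=0}\frac{1}{1-\zeta^{-1}e^{-w}}\int_{X^\zeta\setminus F}\frac{\vartheta\;\omega_\zeta(w)}{d\vartheta-w}\ -\ \Sf .
\end{equation}
The sum runs over the elements of the finite isotropy groups, and $\Sf\in\Z$ counts the eigenvalues of \eqref{eq:DT} that cross zero.

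Theorem \ref{thm:main} follows by the residue theorem from a complete description of the eta form along a coset of the circle.

\begin{thm}\label{thm:rat}
Let $A$ be a perturbation of $(W,E)$ and let $g\in G$.

{\rm(i)} There is a unique rational function $\rho_g(z)$ with coefficients in $\Omega^*(B)/d\Omega^*(B)$ and poles in $S^1\cup\{0,\infty\}$ such that, for all $\zeta\in S^1$,
\begin{equation}\label{eq:reg}
\rho_g(\zeta e^w)+b_{g\zeta}(w)=\te_{g\zeta}(W,E;A)+O(w).
\end{equation}

{\rm(ii)} Let $\sum_k\rho^\star_{g,k}z^k$ be its Laurent expansion at $\star\in\{0,\infty\}$. For every $k\in\Z$ and every perturbation $A_k$ of $(F,E_k^\star)$,
\begin{equation}\label{eq:coef}
\rho^\star_{g,k}=\te_g(F,E_k^\star;A_k)-\ch_g(\Sf_k^\star).
\end{equation}
\end{thm}

By (i), $\rho_g(z)=\te_{gz}$ whenever $z$ is not exceptional. So (ii) determines the function of which Theorem \ref{thm:LM} speaks, coefficient by coefficient.

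Part (i) is essentially known. Rationality is contained in \cite{LM20,LM26}, in the settings of those papers. When $\ker D$ is a vector bundle, \eqref{eq:reg} corresponds to the comparison with the infinitesimal eta form, due to Goette \cite{Go00} for vector fields without zeros and to Liu and Ma \cite{LM22} in general. We give a short independent proof which covers perturbations. Part (ii) and Theorem \ref{thm:main} are, to our knowledge, new even for $B$ a point.

\subsection{The spin Dirac operator and the signature operator}

For the two classical operators the fixed point term simplifies. The first statement is the analogue for eta forms of the Atiyah-Hirzebruch vanishing theorem \cite{AH70}.

\begin{cor}\label{cor:spin}
Let $TX$ have an equivariant spin structure, let $E=\C$, and let $S^1$ act nontrivially on each component of $W$. Then $R=0$ and
$$\te_g(W,\C;A)=\mL_g(W,\C)-\ch_g\big(\Sf(A,0)\big).$$
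In particular, the reduced eta invariant of an odd dimensional spin manifold with such an action is congruent to the local expression $\mL_e$ modulo $\Z$.
\end{cor}

If $\dim X$ is odd and $E=\mS^*$, then $D$ is the odd signature operator. Its kernel is a vector bundle, and we write $\te_g^{\rm sign}(W)$ for its Bismut-Cheeger form. For small $T>0$, let $\Lambda_\pm$ be spanned by the eigensections of $D_T$ whose eigenvalues have moved from $0$ to the positive, respectively negative, side.

\begin{cor}\label{cor:sign}
The $\Lambda_\pm$ are vector bundles whose classes do not depend on the geometry, and
$$\te_g^{\rm sign}(W)=\te_g^{\rm sign}(F)+\mL_g(W,\mS^*)-\tfrac12\ch_g(\Lambda_+-\Lambda_-).$$
The last term vanishes if $\dim H^*(X;\C)=\dim H^*(X^{S^1};\C)$.
\end{cor}

Over a point, $\dim\Lambda_+-\dim\Lambda_-$ plays the role of Dai's $\tau$-invariant \cite{Dai91}.

\subsection{Organization of the paper}

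Section \ref{s2} states the variation and embedding formulas in the form that we use. In Section \ref{s3} we prove Theorem \ref{thm:rat}(i) by embedding $W$ in a sphere bundle, as in the $K$-theoretic proof of the index theorem and its differential version \cite{FL10}.

In Section \ref{s4} we prove Theorem \ref{thm:rat}(ii). The defect in \eqref{eq:coef} is a topological invariant with values in a module of Laurent series. Euler classes act injectively on this module, so it is enough to treat direct images from $F$. This reduction goes back to \cite{AS68} and is also used in \cite{LM20}. For direct images we join the Witten deformation to the deformation in the embedding formula. The deformation \eqref{eq:DT} and its limit come from \cite{Wi82,Ta89,WZ98}, and the estimates follow the method of Bismut and Lebeau \cite{BL91}.

Section \ref{s5} derives Theorem \ref{thm:main} and its corollaries.

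\medskip
\textbf{Notation.} Integration along the fiber satisfies $\int\pi^*\alpha\wedge\alpha'=\alpha\wedge\int\alpha'$. For a form on $B\times[0,1]$, we denote by $\int_0^1$ the integral of its $ds$-component, so that $\phi|_{s=1}-\phi|_{s=0}=\int_0^1d\phi$ modulo exact forms. Except in Lemma \ref{lem:db}, identities of forms on $B$ are understood modulo exact forms.

\section{Eta forms with perturbation}\label{s2}

\subsection{Variation formula}

Consider a norm resolvent continuous path of equivariant families of self-adjoint operators with compact resolvent, odd in the even dimensional case, and invertible at both ends. Its higher spectral flow $\Sf_G\in K_G^*(B)$ \cite{DZ98,Liu21} is, under the suspension isomorphism, its index class over $B\times(0,1)$; see \cite{Wa07}. It is additive and homotopy invariant.

The index class can be read off from the Cayley transforms, and nearby Cayley transforms are homotopic. Hence $\Sf_G$ is \emph{stable} in the following sense. Two paths have the same spectral flow if their resolvents, extended by zero to a common Hilbert bundle, are uniformly close in comparison with the spectral gaps at the ends. The family index is stable in the same way.

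\begin{prop}\label{prop:var}\cite[Theorem 1.2]{Liu21}, \cite[Proposition 3.1]{Liu}
Regard a path of geometries on $(W,E)$ as a family over $B\times[0,1]$, and let $A_0,A_1$ be perturbations at its ends. Then for all $g\in G$,
$$\te_g(A_1)-\te_g(A_0)=\int_0^1\!\int_{W^g/B}\omega_g+\ch_g\big(\Sf_G\{D_0+A_0,D_1+A_1\}\big).$$
\end{prop}

Reversing the grading changes the sign of the eta form. We call $E'\oplus E'^{\op}$ a \emph{pair}. The odd parallel involution which exchanges its two summands is a perturbation. Its eta form is zero, because the diagonal terms cancel in the defining trace and the involution is off-diagonal.

A family of index zero admits a perturbation \cite[Proposition 3.3]{Liu21}. If necessary, for instance for zero dimensional fibers, one first adds a pair over an auxiliary total space on which $S^1$ acts trivially, as in \cite[\S3]{Liu}. We do this tacitly, embedding auxiliary components by the identity.

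In Section \ref{s3} we also allow an arbitrary invariant Euclidean connection $\nabla$ on $TX$ in place of the connection $\nabla^{TX}$ given by the geometry. We then form $\omega_g$ with $\nabla$, and add the Chern-Simons term $\int_{W^g/B}\widetilde{\Td}_g(\nabla^{TX},\nabla)\ch_g(E)$ to $\te_g$. Proposition \ref{prop:var} remains true.

\subsection{Embedding formula}\label{s22}

Let $i:Y\to Z$ be an equivariant embedding of total spaces over $B$, of even codimension. Its normal bundle $p:\nu\to Y$ has a spin$^c$ structure with $\mS_Z|_Y=\mS_Y\widehat\otimes\mS_\nu$. Identify a disk bundle $\{|v|<3\epsilon\}$ in $\nu$ with a tubular neighborhood of $Y$.

For a graded bundle $\mu$ over $Y$, we use the following model of the direct image $i_!\mu$. Let $\hat c(v)$ be the odd self-adjoint Clifford multiplication on $p^*(\mS_\nu^*\widehat\otimes\mu)$, and let $u=\hat c(v)/|v|$. On this bundle take the endomorphism and the connection
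$$V=h(|v|)\,\hat c(v),\qquad p^*\nabla+\tfrac12f(|v|)\,u\nabla u .$$
Here $h>0$, with $h=1$, $f=0$ near $0$, and $h=1/|v|$, $f=1$ for $|v|\ge\epsilon$. Thus $V$ is a parallel unitary for $|v|\ge\epsilon$. Add a pair pulled back from $Y$, with its involution, so that the odd part becomes a product bundle. Extend the odd part and its connection from $\{|v|\le2\epsilon\}$ to $Z$, and extend the even part by means of $V$.

\begin{prop}\label{prop:emb}\cite{BZ93}, \cite[Theorem 3.7]{Liu19}
Assume that the geometry of $Y$ is induced from $Z$, that the horizontal subbundle is tangent to $Y$, and that the fibers of $Y$ are totally geodesic. Let $A_Y$ be a perturbation of $(Y,\mu)$. Let $I_t$ be the isometry of \cite{BL91} which multiplies a section over $Y$ by a normalized cut-off Gaussian of width $t^{-1/2}$. For large $t$, the operator $tV+I_tA_YI_t^*$ is a perturbation of $(Z,i_!\mu)$, and
\begin{equation}\label{eq:emb}
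\te_g(Z,i_!\mu;\,tV+I_tA_YI_t^*)=\te_g(Y,\mu;A_Y)+\int_{Z^g/B}\Td_g\,\gamma_g .
\end{equation}
\end{prop}

Up to normalizing constants, the Bismut-Zhang current $\gamma_g$ is the integral over $t>0$ of the odd forms
\begin{equation}\label{eq:gamma}
\tr_s\big[gV\exp(-(\nabla+tV)^2)\big].
\end{equation}
A summand on which $V$ is parallel does not contribute to \eqref{eq:gamma}. The current satisfies
$$d\gamma_g=\ch_g(i_!\mu)-\Td_g(\nu)^{-1}\ch_g(\mu)\,\delta_{Y^g}.$$
By this equation and integration by parts, \eqref{eq:emb} remains true for other connections on the vertical tangent bundles, provided that along $Y$ the connection for $Z$ is the sum of the connection for $Y$ and $\nabla^\nu$.

\section{The eta form along the circle}\label{s3}

We prove Theorem \ref{thm:rat}(i). Since $F^{gz}=F^g$ for $z\in S^1$, the form
\begin{equation}\label{eq:Phi}
\Phi_g(z)=\frac{\omega_{gz}(F,E|_F)}{\ch_{gz}(\lambda_{-1}N^*)}\in\Omega^*(F^g)
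\end{equation}
is a rational function of $z$. Its poles lie at $0$, $\infty$ and the exceptional points. At the other points of $S^1$ it equals $\omega_{gz}$. Its $k$-th Laurent coefficient at $\star$ is the local index form $\omega_g(F,E_k^\star)$.

\begin{lemma}\label{lem:db}
Modulo exact forms, $b_g(w)$ does not depend on $\vartheta$. Moreover,
\begin{equation}\label{eq:db}
d\,b_g(w)=\int_{W^g/B}\omega_g(w)-\int_{F^g/B}\Phi_g(e^w).
\end{equation}
\end{lemma}

\begin{proof}
We have $d_w\beta=1$. The fiber integral of a form $i_K\alpha$ vanishes, as $K$ is vertical. For two choices of $\vartheta$ we get $\beta-\beta'=d_w(\beta'\beta)$, and $\beta'\beta$ pulls back to zero on the boundary. This proves the first assertion.

Now apply Stokes' formula to $d_w(\beta\omega_g(w))=\omega_g(w)$ on the blow-up of $W^g$ along $F^g$. The boundary term is computed as in Bott's residue formula \cite{Bo67}, \cite[\S7.2]{BGV}. For the form \eqref{eq:theta}, the integral of $\beta$ over the spheres of $N^g$ is $-\det_{N^g}(\Omega+wm)^{-1}$. The restriction of $\omega_g(w)$ to $F^g$ is $\det_{N^g}(\Omega+wm)\,\Phi_g(e^w)$, because the Todd form of $N^g$ is $\det(x/(1-e^{-x}))$ with $x=\Omega+wm$. This gives \eqref{eq:db}.
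\end{proof}

The next proof uses a parity argument. On a real vector bundle with connection, call a form \emph{horizontally even} if all its components have even horizontal degree. These forms constitute an algebra. If the rank is even, a horizontally even form of odd degree has no component of top vertical degree, so its fiber integral is zero.

\begin{lemma}\label{lem:image}
Let $i:Y\to Z$ be as in Section \ref{s22}, and let $\Ind(Y,\mu)=0$. For suitable geometries, connections and perturbations, the families $(Y,\mu)$ and $(Z,i_!\mu)$ have the same $\te_g$ and the same $b_g(w)$ for all $g\in G$.
\end{lemma}

\begin{proof}
Let $N_Y$ be the normal bundle of $F_Y=Y^{S^1}$. Choose all connections over $Y$, including those on the vertical tangent bundle and on $\nu$, to be pulled back from $F_Y$ over a disk bundle in $N_Y$.

On the tubular neighborhood of $Y$ in $Z$, use the metric and the horizontal subbundle defined by $\nabla^\nu$. They are invariant under $v\mapsto-v$, and Proposition \ref{prop:emb} applies. On this neighborhood, equip the vertical tangent bundle and the determinant line of $Z$ with the connections pulled back from $Y$.

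The current $\gamma_g$ is supported in $\{|v|\le\epsilon\}$, where $\Td_g$ is an even form pulled back from $Y^g$. The forms \eqref{eq:gamma} are polynomials, with functions as coefficients, in the vertical $1$-forms $\nabla v$ and in curvature forms of the base. They are therefore horizontally even on $\nu^g\to Y^g$, which has even rank. So the last term of \eqref{eq:emb} is zero, and the eta forms agree.

Write $\omega_Y,\omega_Z$ for the two forms $\omega_g(w)$. Then $\omega_Z=p^*\omega_Y\wedge U$, where $U$ is an equivariant Thom form of $\nu^g$. Its support lies in $\{|v|\le\epsilon\}$ and its fiber integral is $1$ \cite{MQ86}.

Near $F_Y$, the neighborhood of $Y$ is an open subset of the bundle $N_Y\oplus\nu\to F_Y$. Choose $\vartheta_Y$ and $\vartheta_Z$ to be given there by formula \eqref{eq:theta} for the bundles $N_Y$ and $N_Y\oplus\nu$. This gives the required boundary values. Let $\chi$ be a radial cut-off function on $N_Y$, equal to $1$ near $F_Y$ and with small support. Pull $\chi$ and $\beta_Y$ back to $\nu$. Then
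$$d_w\big((1-\chi)\beta_Y\beta_Z\,\omega_Z\big)=(1-\chi)(\beta_Z-\beta_Y)\,\omega_Z-d\chi\,\beta_Y\beta_Z\,\omega_Z,$$
and all these forms are smooth on $Z^g$. Hence
$$\int\beta_Z\,\omega_Z=\int(1-\chi)\beta_Y\,\omega_Z+\int\big(\chi\beta_Z+d\chi\,\beta_Y\beta_Z\big)\,\omega_Z .$$
The last integrand is odd and horizontally even on $(N_Y\oplus\nu)^g\to F_Y^g$, which has even rank. Its integral is thus zero. Integrating the other term along $\nu^g$ gives $\int(1-\chi)\beta_Y\omega_Y$. This equals $\int\beta_Y\omega_Y$, by the same parity argument on $N_Y^g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rat}(i)]
Uniqueness holds because \eqref{eq:reg} prescribes $\rho_g(\zeta)$ at all non-exceptional $\zeta$. Call a family of index zero \emph{regular} if $\rho_g$ exists for every $g$.

\medskip
\textbf{Step 1}: \emph{Regularity depends only on the class of $E$ in $K_G(W)$.}

Take a path of geometries and connections, with perturbations at its ends and spectral flow $x$. The function
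\begin{equation}\label{eq:drho}
\sigma_g(z)=\int_0^1\!\int_{F^g/B}\Phi_g(z)+\ch_{gz}(x)
\end{equation}
is rational, since its second term is a Laurent polynomial. Apply Lemma \ref{lem:db} over $B\times[0,1]$, and use $\Phi_{g\zeta}(z)=\Phi_g(\zeta z)$. With superscripts denoting the two ends, we get
$$\sigma_g(\zeta e^w)+b^1_{g\zeta}(w)-b^0_{g\zeta}(w)=\int_0^1\!\int_{W^{g\zeta}/B}\omega_{g\zeta}(w)+\ch_{g\zeta}(x)+O(w).$$
By Proposition \ref{prop:var}, the right side is $\te_{g\zeta}(A_1)-\te_{g\zeta}(A_0)+O(w)$. So one end is regular if and only if the other is, and $\rho_g$ changes by $\sigma_g$. Adding a pair with its involution changes neither $\te_g$ nor $b_g$. This proves the claim.

\medskip
\textbf{Step 2}: \emph{Reduction to a trivial action.}

If $S^1$ acts trivially on $W$, then $b_g=0$, and $\te_{gz}$ is a Laurent polynomial in $z$ because only finitely many weights occur. Such a family is regular.

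In general, embed $W$ equivariantly in a complex representation $U$ of $G$, and let $S^U=U\cup\{\infty\}$. Let $\Sigma$ be a point if $\dim X$ is even, and a circle with trivial action if $\dim X$ is odd. We have embeddings of even codimension over $B$,
$$W\xrightarrow{\ i\ }Z=B\times\Sigma\times S^U\xleftarrow{\ j\ }B\times\Sigma\times\{0\},$$
and the fibers of $Z$ have an equivariant spin$^c$ structure.

The class $i_!E$ has compact support in $B\times\Sigma\times U$. By the equivariant Thom isomorphism, it equals $j_!E'$ for some $E'\in K_G(B\times\Sigma)$. Direct images preserve the index, so $E'$ has index zero. The family $(B\times\Sigma,E')$ is regular. By Lemma \ref{lem:image} and Step 1, so are $(Z,j_!E')$, $(Z,i_!E)$ and $(W,E)$.
\end{proof}

\section{Witten deformation and higher spectral flow}\label{s4}

In this section the metric and the horizontal subbundle of $W$ are fixed but arbitrary, and we use their own connection $\nabla^{TX}$. The embedding $i:F\to W$ satisfies the hypotheses of Proposition \ref{prop:emb}. We identify a neighborhood of $F$ with a disk bundle in $p:N\to F$ by the fiberwise normal exponential map.

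We consider the operators
$$P_{T,t}=D-\ii\,T\,c(K)+tV,\qquad T\in\R,\quad t\ge0,\quad\tau=|T|+t .$$
The value $t>0$ is allowed only if $E=i_!\mu$, with $V$ as in Section \ref{s22}. In that case $E|_F$ is the sum of $\Lambda N^*\widehat\otimes\mu$ and a pair. Near $F$, the endomorphism $V$ coincides with the sum $V_0$ of $\hat c(v)$ and the involution of this pair. We write $\mu_k$ for the part of $\mu$ such that $\mS_F\otimes\mu_k$ has weight $k$.

\subsection{The model operator}

Let $\mH_k^N$ be the bundle over $B$ of fiberwise $L^2$ sections of weight $k$ of $p^*(\mS_F\widehat\otimes\Lambda N\widehat\otimes E|_F)$ on the total space of $N$. On it we have
$$P^N_{T,t}=D^H+Q_{T,t},\qquad Q_{T,t}=D^N-\ii\,T\,c(K)+tV_0 .$$
Here $D^N$ is the Euclidean Dirac operator on the fibers of $N$, and $D^H$ is the horizontal Dirac operator for the pulled back connection.

The operator $Q_{T,t}$ is odd and is invariant under the structure groups. It therefore anticommutes with $D^H$, and the eigenspaces of $Q_{T,t}^2$ define graded bundles with connection over $F$. On each of these, $D^H$ is the twisted Dirac operator of $F$.

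\begin{lemma}\label{lem:osc}
For $\tau>0$, the operator $Q_{T,t}$ has discrete spectrum in weight $k$ on each fiber of $N$.

{\rm(a)} If $t=0$, its kernel is the bundle $E_k^\infty$ for $T>0$ and $E^0_k$ for $T<0$.

{\rm(b)} If $t>0$, its kernel is $\mu_k$.

\noindent These identifications preserve gradings, connections and $G$-actions. If $Tt=0$ and $\tau\ge1$, the nonzero eigenvalues have modulus at least $c\sqrt\tau$, for some $c>0$.
\end{lemma}

\begin{proof}
Split a fiber of $N$ into weight lines. Then $Q_{T,t}$ is a sum of anticommuting operators, so it suffices to treat one line, with coordinate $v$ and weight $n>0$. Let $\varepsilon$ be the creation operator on $\Lambda N$ and $\iota$ the annihilation operator on $\Lambda N^*$. On $\Lambda N\widehat\otimes\Lambda N^*$ we have
$$Q_{T,t}=2(\delta+\delta^*),\qquad\delta=\varepsilon(\partial_{\bar v}+av)+a'v\,\iota,\qquad a=\pi nT,\quad a'=t/2 .$$
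Put $\kappa=\sqrt{a^2+a'^2}$. Then $Q_{T,t}^2/4$ is the sum of the scalar operator
$$-\partial_v\partial_{\bar v}+\kappa^2|v|^2-a(v\partial_v-\bar v\partial_{\bar v}+1)$$
and a constant matrix. The scalar operator has eigenvalues $(\kappa+a)j+(\kappa-a)(l+1)$ with $j,l\ge0$, in weight $j-l$. The matrix has eigenvalues $a\pm\kappa$ on the even part, which has weight zero, and eigenvalues $0$ and $2a$ on the odd part. Fixing the weight bounds $j-l$, which gives discreteness.

If $t>0$, then $\kappa>|a|$. The kernel is spanned by $e^{-\kappa|v|^2}$ times an even vector of weight zero. On the whole fiber of $N$ we obtain an even line. The structure group of $N$ is a product of unitary groups, and it acts trivially on this line because its maximal torus does. On the pair in $E|_F$ we have $Q_{T,t}^2\ge t^2$. This proves (b).

If $t=0$, the twisting bundle plays no role. For $T>0$ the kernel consists of a Gaussian times the holomorphic polynomials with values in $\Lambda^0N$. For $T<0$ it consists of a Gaussian times the antiholomorphic polynomials with values in $\Lambda^rN$. This proves (a). The last assertion follows from the list of eigenvalues.
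\end{proof}

Near $F$, identify $\mS\widehat\otimes E$ with the pulled back bundle by radial parallel transport, and multiply by the square root of the ratio of the volume densities to make the identification unitary. Let $\chi$ be a radial cut-off function with small support, equal to $1$ near $F$. By identifying the sections supported in $\{\chi=1\}$, we regard $\mH_k$ and $\mH_k^N$ as subbundles of one Hilbert bundle. Resolvents are extended by zero.

\begin{lemma}\label{lem:approx}
Fix $k$. Let $C$ be a self-adjoint operator on $\mH_k^N$, which may depend on $(T,t)$ but is uniformly bounded. As $\tau\to\infty$,
$$\big\|(P_{T,t}+\chi C\chi-\ii)^{-1}-(P^N_{T,t}+C-\ii)^{-1}\big\|=O(\tau^{-1/2}).$$
The estimate is uniform on $B$ and in compact families of connections on $E$.
\end{lemma}

\begin{proof}
On $\mH_k$ we have $\nabla_K=2\pi\ii(m-k)$. Hence
\begin{equation}\label{eq:boch}
D_T^2=D^2+T^2|K|^2+4\pi kT+T\Theta,
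\end{equation}
where $\Theta$ is a bundle endomorphism independent of $k$ and $T$. The endomorphism $V$ anticommutes with Clifford multiplication, so $P_{T,t}^2=D_T^2+t^2V^2+O(t)$.

Let $\varrho$ be the fiberwise distance to $F$, truncated at $1$. Both $|K|^2$ and $V^2$ are bounded below by a positive multiple of $\varrho^2$. So for $u\in\mH_k$ and $\tau\ge1$,
\begin{equation}\label{eq:apriori}
\|\nabla u\|^2+\tau^2\|\varrho u\|^2\le c_1\big(\|P_{T,t}u\|^2+\tau\|u\|^2\big).
\end{equation}
Suppose that $\|u\|+\|P_{T,t}u\|=O(1)$. Applying \eqref{eq:apriori} to $u$, and then to $\varrho u$, gives
\begin{equation}\label{eq:est1}
\|\varrho u\|=O(\tau^{-1/2}),\qquad\|\varrho^2u\|=O(\tau^{-1}).
\end{equation}

On the model, $\|P^N_{T,t}u'\|^2=\|D^Hu'\|^2+\|Q_{T,t}u'\|^2$. The inequality \eqref{eq:apriori} holds for $Q_{T,t}$ on each fiber of $N$, with $|v|$ in place of $\varrho$. Also $D^H+D^N$ is elliptic. So $\|u'\|+\|P^N_{T,t}u'\|=O(1)$ implies
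\begin{equation}\label{eq:est2}
\big\||v|u'\big\|=O(\tau^{-1/2}),\qquad\|\nabla(\chi u')\|=O(\tau^{1/2}).
\end{equation}

The fibers of $F$ are totally geodesic. Hence a radially parallel frame differs from the model frame by $O(\varrho^2)$, and the density ratio is $1+O(\varrho^2)$. The connections differ from the pulled back ones by $O(\varrho)$; compare \cite[Section 8]{BL91}. The field $K$ is linear in these coordinates, and $V=V_0$ on the support of $\chi$. Consequently
$$P_{T,t}\,\chi-\chi\,P^N_{T,t}=O(\varrho^2)\,\nabla\circ\chi+O(\varrho)+\tau\,O(\varrho^3),$$
where the middle term includes $c(d\chi)$. We also have $(\chi C\chi)\chi-\chi C=\chi C(\chi^2-1)$, with $\chi^2-1=O(|v|)$. By \eqref{eq:est1} and \eqref{eq:est2}, each of these error terms, applied to $u'$ and paired with $u$, is $O(\tau^{-1/2})$.

Let $\mathcal R$ and $\mathcal R^N$ be the two resolvents in the statement. Taking $u=\mathcal R^*f$ and $u'=\mathcal R^Nf'$, with unit vectors $f,f'$, we obtain $\|\mathcal R\chi-\chi\mathcal R^N\|=O(\tau^{-1/2})$. By \eqref{eq:est1} and \eqref{eq:est2} again, the parts of $\mathcal R$, $\mathcal R^N$ and their adjoints outside $\{\chi=1\}$ are $O(\tau^{-1/2})$. The lemma follows.
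\end{proof}

Let $J_T$ be the identification of the sections of $\mS_F\widehat\otimes E_k^\star$ with $\ker Q_{T,0}$, followed by multiplication by $\chi$. Take $t=0$, and let $C$ be $A_k$ on this kernel and zero on its complement. Lemmas \ref{lem:osc} and \ref{lem:approx} show that the resolvent of $D_T+J_TA_kJ_T^*$ on $\mH_k$ is within $O(|T|^{-1/2})$ of the resolvent of $D_F^{E_k^\star}+A_k$.

Hence $D_T+J_TA_kJ_T^*$ is invertible for all large $|T|$ of the appropriate sign, and \eqref{eq:sfk} is well defined. With $C=0$ we see that $\Ind(F,E_k^\star)$ is the weight $k$ part of $\Ind(W,E)$. In particular $\Ind(F,R)=\Ind(W,E)$.

By ellipticity, the lower bound of $|D|$ on $\mH_k$ tends to infinity with $|k|$. So for large $|k|$, the operator $D+sA$ is invertible on $\mH_k$ for $0\le s\le1$. By \eqref{eq:boch}, so is $D_T$ for $kT\ge0$. Since $E_k^\infty=0$ for $k\gg0$ and $E_k^0=0$ for $k\ll0$, we get
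\begin{equation}\label{eq:finite}
\Sf_k^\infty=0\quad\text{for }k\gg0,\qquad\Sf_k^0=0\quad\text{for }k\ll0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:rat}(ii)}

Fix $g$ and $\star$. For $E$ of index zero, put
$$\Delta_k(E)=\rho^\star_{g,k}-\te_g(F,E_k^\star;A_k)+\ch_g(\Sf_k^\star).$$
We have to show that $\Delta_k(E)=0$.

\medskip
\textbf{Step 1}: \emph{$\Delta_k(E)$ depends only on the class of $E$ in $K_G(W)$.}

Join two choices of the metric and connection on $E$, and of $A$ and $A_k$, by a path. Let $x$ be the spectral flow of $D+A$ on $\mH_k$, and let $y$ be that of $D_F^{E_k^\star}+A_k$. Put
$$\phi=\int_0^1\!\int_{F^g/B}\omega_g(F,E^\star_k).$$
By \eqref{eq:drho}, $\rho^\star_{g,k}$ changes by $\phi+\ch_g(x)$. By Proposition \ref{prop:var}, $\te_g(F,E_k^\star;A_k)$ changes by $\phi+\ch_g(y)$. By Lemma \ref{lem:approx} and stability, $y$ is also the spectral flow of $D_T+J_TA_kJ_T^*$ along the path. Homotopy invariance then shows that $\Sf_k^\star$ changes by $y-x$. So $\Delta_k$ does not change.

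Furthermore, $\Delta_k$ is additive and $\Delta_k(E^{\op})=-\Delta_k(E)$. A pair is isomorphic to its opposite, so $\Delta_k$ vanishes on pairs. This proves the claim.

\medskip
\textbf{Step 2}: \emph{$\Delta_k(i_!\mu)=0$ if $\Ind(F,\mu)=0$.}

Choose a perturbation $A_\mu$ of $(F,\mu)$, and denote its weight $k$ part by $A_{\mu,k}$. For large $\tau$, consider the segment
$$T=\pm(\tau-t),\qquad0\le t\le\tau,$$
with the sign $+$ if $\star=\infty$ and $-$ if $\star=0$. Let $\varphi(x)=\operatorname{sign}(x)\max(1-|x|,0)$, with $\varphi(0)=0$. For $t>0$, define $C_t$ on $\mH_k^N$ to be $A_{\mu,k}$ on $\ker Q_{T,t}$, using Lemma \ref{lem:osc}(b), and $\varphi(Q_{T,t})$ on the complement. The kernel has constant rank for $t>0$, so $C_t$ is continuous there. Its norm is bounded independently of $\tau$.

We claim that $C_t$ has a limit as $t\downarrow0$. On a fiber of $N$, in weight $k$, the operators $Q_{T,t}$ form an analytic self-adjoint family with compact resolvent. By Rellich's theorem, the eigenvalues which vanish at $t=0$ and their eigenprojections are analytic in $t$. Each such eigenvalue is identically zero or has a fixed sign for small $t>0$. So the limit exists, and it is supported on $\ker Q_{\pm\tau,0}$. It has the form
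$$C_0=A_{\mu,k}\oplus\Gamma\qquad\text{with respect to}\qquad E_k^\star=\mu_k\oplus E',$$
where $\Gamma$ is an odd self-adjoint involution of $E'$. The splitting and $\Gamma$ are invariant under the structure groups, hence parallel and $G$-equivariant. Thus $E'$ is a pair. We choose $A_k=C_0$, and get
\begin{equation}\label{eq:end1}
\te_g(F,E_k^\star;A_k)=\te_g(F,\mu_k;A_{\mu,k}).
\end{equation}

On $\ker Q_{T,t}$, the operator $P^N_{T,t}+C_t$ is $D_F^{\mu_k}+A_{\mu,k}$. On the complement, its square is
$$(D^H)^2+\big(Q_{T,t}+\varphi(Q_{T,t})\big)^2\ge1 .$$
So it has a spectral gap independent of $t$ and $\tau$. By Lemma \ref{lem:approx}, for large $\tau$ the operators $P_{T,t}+\chi C_t\chi$ are invertible along the whole segment, with a uniform gap.

At $t=0$ this path starts at $D_T+J_TA_kJ_T^*$. At $t=\tau$ we have $\varphi(Q_{0,\tau})=0$ by Lemma \ref{lem:osc}. So, up to an operator whose norm tends to zero as $\tau\to\infty$, the path ends at $(D+A)|_{\mH_k}$, where
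$$A=\tau V+I_\tau A_\mu I_\tau^*.$$
With this choice of $A$, therefore, $\Sf_k^\star=0$.

Now apply \eqref{eq:emb} at $gz$, where $z$ is not exceptional. Then $W^{gz}=F^g$. On this set $V$ is parallel, so $\gamma_{gz}=0$. Hence $\rho_g(z)=\te_{gz}(F,\mu;A_\mu)$, and $\rho^\star_{g,k}=\te_g(F,\mu_k;A_{\mu,k})$. Together with \eqref{eq:end1}, this gives $\Delta_k(i_!\mu)=0$.

\medskip
\textbf{Step 3}: \emph{The general case.}

Embed $W$ equivariantly in a real representation of $G$, and let $U$ be the orthogonal complement of its $S^1$-fixed subspace. Since $S^1$ is central, $U$ has a $G$-invariant complex structure with positive weights. The $U$-component of the embedding is an invariant section of $W\times U$ which vanishes exactly on $F$. Its Koszul complex shows that the class $\lambda=\lambda_{-1}(U^*)$ is supported on $F$. By the Thom isomorphism,
$$\lambda\cdot E=i_!\mu\quad\text{in }K_G(W)$$
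for some $\mu$, and $\Ind(F,\mu)=\lambda\Ind(W,E)=0$.

Let $\lambda_j(g)$ be the character of the weight $j$ part of $\lambda$. Tensoring $E$ and the perturbations with a representation of weight $j$ shifts $k$ by $j$, and multiplies each term of $\Delta_k$ by the character of that representation. So Steps 1 and 2 give
$$\Big(\sum_j\lambda_j(g)z^j\Big)\Big(\sum_k\Delta_k(E)z^k\Big)=\sum_k\Delta_k(i_!\mu)z^k=0 .$$
The first factor is a nonzero Laurent polynomial with complex coefficients, since $\lambda_0(g)=1$. By \eqref{eq:finite}, the second factor is a formal Laurent series in $z$ if $\star=0$, and in $z^{-1}$ if $\star=\infty$. The first factor is invertible in $\C((z))$ and in $\C((z^{-1}))$. Hence $\Delta_k(E)=0$ for all $k$. \qed

\section{Localization formula}\label{s5}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply the residue theorem to $\rho_g(z)\,dz/(z-1)$. Expanding $1/(z-1)$ at $\infty$ and at $0$ gives
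$$-\Big(\Res_{z=\infty}+\Res_{z=0}\Big)\frac{\rho_g(z)\,dz}{z-1}=\sum_{k\ge0}\rho^\infty_{g,k}+\sum_{k<0}\rho^0_{g,k}.$$
By \eqref{eq:coef}, \eqref{eq:R} and \eqref{eq:sf}, the right side is $\te_g(F,R;A_F)-\ch_g(\Sf(A,A_F))$.

Near $\zeta\in S^1$, put $z=\zeta e^w$, so that $dz/(z-1)=dw/(1-\zeta^{-1}e^{-w})$. This form is regular at $w=0$ if $\zeta\ne1$, and has a simple pole of residue $1$ if $\zeta=1$. By \eqref{eq:reg},
$$\sum_{\zeta\in S^1}\Res_{z=\zeta}\frac{\rho_g(z)\,dz}{z-1}=\te_g(W,E;A)-\mL_g(W,E).$$
There are no other poles, so the two expressions are equal. This is \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spin}]
On a component of $F$, let $n>0$ be the sum of the weights of $N$. For the spin lift, $\mS_F$ has weight $-n/2$. So all weights of $\mS_F\otimes E^\infty$ are at most $-n/2$, and all weights of $\mS_F\otimes E^0$ are at least $n/2$. Hence $R=0$, the index vanishes, and Theorem \ref{thm:main} applies.
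\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sign}]
Here $E|_F=\mS_F^*\otimes\Lambda N^*$, regarded as ungraded. The weights of $\mS_F\otimes E^0$ are nonnegative. Those of $\mS_F\otimes E^\infty$ are nonpositive, and $E^\infty_0=\mS_F^*$. Thus $R=\mS_F^*$, and $D_F^R$ is the odd signature operator of $F$. Let $A$ and $A_F$ be the projections onto the kernels.

The bundle $\mS\otimes\mS^*$ is one of the two eigenbundles of the Clifford volume element on $\Lambda T^*X\otimes\C$. These are exchanged by the parity operator, which anticommutes with $D_T$. On forms,
$$D_T=d_T+d_T^*,\qquad d_T=d+\ii\,T\,i_K,$$
and $d_T^2=2\pi kT$ in weight $k$. So $D_T^2\ge4\pi kT$ on $\mH_k$. Harmonic forms have weight zero. Hence all terms of \eqref{eq:sf} with $k\ne0$ vanish.

In weight zero, $d_T$ is a differential. For $T>0$ its cohomology has the dimension of $H^*(X^{S^1};\C)$ \cite{Wi82,AB84}. So for $T>0$ the kernels of $D_T$ on $\mH_0$ form a bundle of the same rank as $\ker D_F^R$. Let $\Pi_T$ be the projection onto this bundle. Then $D_T+\Pi_T$ is a continuous invertible path for $T>0$. By Lemma \ref{lem:approx} and the equality of ranks, $\Pi_T-J_TA_FJ_T^*\to0$ as $T\to\infty$.

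The spectral flow therefore comes only from small $T$. There no eigenvalue changes sign for $T>0$, so $\Lambda_\pm$ are vector bundles, and
$$\Sf(A,A_F)=-[\Lambda_-],\qquad[\ker D]=[\ker D_F^R]+[\Lambda_+]+[\Lambda_-].$$
Insert this in \eqref{eq:main}, and subtract $\frac12\ch_g(\ker D)$ from both sides. This gives the formula. The same construction over $B\times[0,1]$ shows that $[\Lambda_\pm]$ do not depend on the geometry. If the total Betti numbers of $X$ and $X^{S^1}$ agree, then $\Lambda_\pm=0$.
\end{proof}

\begin{rem}
The simplest example shows the normalizations. Let $S^1$ rotate $X=\R/\Z$, and twist $-\ii\,\partial_s$ by the connection $d+2\pi\ii\,a\,ds$, with $0<a<1$. Then $F$ is empty, $\vartheta=ds$ and $m=a$. So $b_e(w)=-e^{aw}/w$ and $\mL_e=-a-\frac12$. In weight $k$, the operator $D_T$ is multiplication by $2\pi(a-k)-T$. Only $k=0$ contributes to \eqref{eq:sf}, and $\Sf=-1$. Formula \eqref{eq:point} gives the classical value $\bar\eta(D)=\frac12-a$.
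\end{rem}

\end{document}
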